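\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
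\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cox}{\operatorname{Cox}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lct}{\operatorname{lct}}

\title[K-stability for bundles of rank $4$]{K-stability of moduli spaces of rank $4$ bundles near totally degenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a general complex curve of any genus $g\ge 2$. We prove that the moduli space of semistable bundles of rank $4$ with fixed determinant on $C$ is K-polystable. In odd degree it is a K-stable Fano manifold, so it has a K\"ahler--Einstein metric. The same holds for a general hyperelliptic curve, and for a general member of any family that specializes to a totally degenerate curve without separating nodes. We also determine the K-polystable limit of the moduli spaces at such a curve.
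\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. For a smooth projective curve $C$ of genus $g\ge 2$, let $M_C(r,d)$ be the moduli space of semistable bundles of rank $r$ with a fixed determinant of degree $d$. It is a Fano variety, smooth when $r$ and $d$ are coprime. Xu and Zhuang pose the following problem in \cite[Problem 9]{XZ} (see also \cite{Kel}).

\medskip

\noindent
{\bf Problem}. {\it Show that $M_C(r,d)$ is K-stable, and describe the limits of these varieties in the K-moduli space.}

\medskip

In rank $2$ and odd degree, K-stability was proved for a general curve by Keller \cite{Kel}, using a degeneration, and for every curve of genus $\ge 3$ by Cheltsov and Ross \cite{CR}. In higher rank the tangent sheaf is known to be stable (see \cite{WW}), but we know of no published result on K-stability.

In this paper we solve the problem for a general curve in rank $4$, with no restriction on the genus. Theorem \ref{main-thm} says that $M_C(4,d)$ is K-polystable, and K-stable for odd $d$, for all smooth curves in a Zariski open subset of $\overline{M}_g$ containing every totally degenerate curve without separating nodes. This subset meets the hyperelliptic locus in every genus (Corollary \ref{hyp-cor}). The K-polystable limit at each of these nodal curves is found in Theorem \ref{limit-thm}. We do not settle the problem for every curve, nor in rank $\ge 5$.

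The limit is a compactification $X_0$ of a torus torsor over $P^{2g-2}$, where $P$ is the moduli space of parabolic bundles on the line with three marked points. Degenerations of algebras of conformal blocks of this kind were constructed by Manon \cite{Man}. We obtain ours from twisted curves, so that the torsion points of the Jacobian act on it. In rank $2$ the space $P$ is a point and $X_0$ is toric. In rank $4$ it is a threefold, and we have to bound orders of vanishing of sections of all line bundles on it at once.

We do this at very stable bundles, i.e., at bundles without nonzero nilpotent Higgs fields. Two ideas are taken from \cite{CR}: to locate the center of an invariant valuation by a fixed point theorem, and to differentiate sections at the cost of a twist that does not depend on the order. In \cite{CR} the differential operators come from the heat equation, which involves only the quadratic Hitchin Hamiltonians. On $P$ these vanish identically, and we use Serre vanishing on the moduli space of Higgs bundles instead (Proposition \ref{diff-prop}). The resulting bound is linear in the line bundle, so it can be averaged over the weights of the torus.

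It remains to find a very stable bundle in the center (Proposition \ref{vs-prop}). We do not show that the fixed points are very stable. We show that each of them misses one of four closed subsets which cover the complement of the very stable locus and are permuted transitively by the symmetries of $P$.

\section{Sections of line bundles near very stable bundles}\label{sections-sec}

\subsection{Background on parabolic bundles}

Let $w$ be the coordinate on $\P^1$, let $K$ be the canonical bundle, and set $D=\{0,1,\infty\}$. A {\it parabolic bundle} is a rank $4$ bundle $E$ on $\P^1$ together with a chain of lattices $(E_{p,j})_{j\in\Z}$ for each $p\in D$. Here $E_{p,0}$ is the stalk of $E$, the sublattice $E_{p,j+1}\sub E_{p,j}$ has colength $1$, and $E_{p,j+4}={\mathfrak m}_pE_{p,j}$. Equivalently, $E$ is a bundle on the orbifold line $\P^1_{4,4,4}$ whose three orbifold fibers are regular representations of $\mu_4$. Stability will refer to slopes on this orbifold.

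Let $\PP$ be the stack of parabolic bundles with a fixed determinant. It is smooth and irreducible of dimension $3$. Shifting the indices $j$ identifies the stacks for different degrees. The $4$-torsion line bundles on $\P^1_{4,4,4}$ form the group
$$H=\{(h_0,h_1,h_\infty)\in(\Z/4)^3 \ |\ h_0+h_1+h_\infty=0\},$$
and tensoring with $h\in H$ shifts the indices at $p$ by $h_p$.

For $p\in D$ and $j\in\Z/4$, forgetting the lattices at $p$ with index $j$ modulo $4$ defines a $\P^1$-fibration of $\PP$. We write $C_{p,j}$ for its fiber through a given point. The {\it labels} of a line bundle $L$ on $\PP$ are the integers
$$a_{p,j}(L)=\deg(L|_{C_{p,j}}).$$
All labels of $\om^{-1}=\om_{\PP}^{-1}$ are equal to $2$, and $H^0(\PP,L)=0$ if some label is negative. By \cite{LS,Pauly}, the labels determine $L$, and the {\it level} $\ell=\sum_j a_{p,j}$ is independent of $p$. Furthermore, if $\deg E=0$ and the labels are nonnegative, then $h^0(\PP,L)$ is the dimension of the space of $\mathfrak{sl}_4$ conformal blocks of level $\ell$ on $(\P^1,D)$ for the weights with affine Dynkin labels $(a_{p,j})_j$.

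We denote by $P$ the moduli space of semistable parabolic bundles, and by $P^s\sub P$ the stable locus. The substack $\PP^s$ of stable bundles is a $\mu_4$-gerbe over the smooth variety $P^s$.

\begin{lemma}\label{cox-lem}
The complement of $\PP^s$ in $\PP$ has codimension $\ge 2$, and $P$ is a klt Fano variety. The ring $\Cox(P)=\bigoplus_{L\in\Pic\PP}H^0(\PP,L)$ is finitely generated and has klt singularities.
\end{lemma}

\begin{proof}
The stack of pairs $F\sub E$, with $F$ a subbundle of rank $n$, has dimension $3+\chi(F^\vee\ot E/F)$. At each orbifold point the ages of $F^\vee\ot E/F$ add up to
$$\sum_{a\in I,\ b\notin I}\Big\{\frac{b-a}{4}\Big\}=\frac{3n}{2}-\frac{n(n-1)}{2}=\frac{n(4-n)}{2},$$
where $I\sub\Z/4$ is the set of characters occurring in $F$. By Riemann--Roch,
$$\chi(F^\vee\ot E/F)=\deg(F^\vee\ot E/F)-n(4-n)/2.$$
If $F$ violates stability, this integer is $\le -3/2$, hence $\le -2$. This proves the first claim.

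The parabolic weights are equally spaced, so the polarization of $P$ pulls back to a power of $\om^{-1}$. By the first claim its powers have the same sections on $P$ and on $P^s$. Hence $P\setminus P^s$ contains no divisor, and $-K_P$ is an ample $\Q$-Cartier divisor. Reductive quotients of singularities of klt type are of klt type by \cite{BGLM}, so $P$ is klt. Finally, the Cox ring of a klt Fano variety is finitely generated and klt (apply \cite{GOST} to a small $\Q$-factorialization).
\end{proof}

The cotangent space to $P^s$ at $E$ consists of {\it Higgs fields}, i.e., of traceless maps $\Phi:E\to E\ot K(D)$ sending each $E_{p,j}$ to $E_{p,j+1}\ot K(D)$. We denote by
$$e_{p,j}(\Phi):E_{p,j-1}/E_{p,j}\to E_{p,j}/E_{p,j+1}$$
the induced map. It vanishes exactly when $\Phi$ annihilates the tangent vector to $C_{p,j}$. We call a point of $P^s$ {\it very stable} if it has no nonzero nilpotent Higgs fields. This is an open condition.

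\begin{lemma}\label{span-lem}
Let $x\in P^s$ be very stable.

\noindent
(i) The tangent vectors to the twelve curves $C_{p,j}$ span $T_xP$.

\noindent
(ii) For any $(p,j)$, the map from the flag variety of $E_{p,j}/E_{p,j+4}$ to $\PP$, obtained by varying the intermediate lattices, is smooth at the flag of $x$.
\end{lemma}

\begin{proof}
An endomorphism that shifts the chain at $p$ by $n$ steps has trace in ${\mathfrak m}_p^{\lceil n/4\rceil}$. Note also that $\tr\Phi^m$ is a section of $K(D)^m\simeq\OO(m)$.

(i) If all $e_{p,j}(\Phi)$ vanish, then $\Phi$ shifts each chain by two steps. So $\tr\Phi^m$ has at least $3\lceil m/2\rceil>m$ zeros, for every $m\ge 1$. Hence $\Phi$ is nilpotent, and $\Phi=0$.

(ii) A Higgs field annihilating the tangent space to the flag variety sends $E_{p,j}$ to ${\mathfrak m}_pE_{p,j}\ot K(D)$. Then $\tr\Phi^m$ vanishes to order $m$ at $p$, and it also vanishes at the other points of $D$. Again $\Phi=0$.
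\end{proof}

\subsection{Differential operators with a bounded twist}

The next result plays the role of \cite[Prop.\ 3.4]{CR}.

\begin{prop}\label{diff-prop}
Let $x\in P^s$ be very stable. There exists $k_0>0$ such that for every line bundle $L$ on $P^s$ and every $n\ge 0$, each element of $S^nT_xP\ot\om^{-k_0}|_x$ is the symbol at $x$ of a differential operator $L\to L\ot\om^{-k_0}$ of order $\le n$ on $P^s$.
\end{prop}

\begin{proof}
{\bf Step 1}. Perturb the parabolic weights slightly, so that semistable Higgs bundles are stable and the points of $P^s$ remain stable. Let $\MM\supset T^*P^s$ be the moduli space of stable Higgs bundles. The Hitchin map from $\MM$ to an affine space is projective, and it has a polarization given by a determinant of cohomology of the underlying parabolic bundle (see \cite{Fal,Yok}). Thus, the polarization is the pullback of a line bundle $A$ on $\PP$.

The restriction of the Hitchin map to $T^*_xP$ is given by homogeneous polynomials with no common zero except the origin. So it is finite, and $T^*_xP$ is closed in $\MM$. By Serre vanishing, after replacing $A$ by a power, we have $H^1(\MM,A)=0$, and the restriction
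\begin{equation}\label{res-eq}
H^0(\MM,A)\to H^0(T^*_xP,A)=\bigoplus_n S^nT_xP\ot A|_x
\end{equation}
is surjective.

\noindent
{\bf Step 2}. We lift sections of $A$ to operators using the standard sheaf version of quantum Hamiltonian reduction (see \cite{KR,BPW}). Choose an open substack $[Y/J]\sub\PP$ containing the underlying bundles of all points of $\MM$, where $Y$ is a smooth variety and $J=\operatorname{GL}_N$. Let $\mathfrak j$ be the Lie algebra of $J$, and let $W$ be the stable part of the zero fiber of the moment map $T^*Y\to{\mathfrak j}^*$. The stabilizers on $W$ are finite, so the moment map is smooth along $W$. The map $\pi:W\to\MM$ is a good quotient.

Take the Rees module, with parameter $\hbar$, of differential operators $L\to L\ot A$ on $Y$, and reduce it modulo $\hbar^{n+1}$. The result localizes to a Zariski sheaf $\DD$ on $T^*Y$, whose subquotients $\hbar^i\DD/\hbar^{i+1}\DD$, for $i\le n$, are pullbacks of $A$. The Lie algebra $\mathfrak j$ acts on $L$ by first order operators, and we set
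$$\NN=\big(\pi_*((\DD/\DD{\mathfrak j})|_W)\big)^J.$$
The components of the moment map form a regular sequence along $W$, the map $\pi$ is affine, and $J$ is reductive. Hence $\NN$ is a successive extension of $n+1$ copies of $A$. Since $H^1(\MM,A)=0$, the symbol map $H^0(\MM,\NN)\to H^0(\MM,A)$ is surjective.

This map and \eqref{res-eq} respect the gradings given by rescaling of Higgs fields. Over $T^*P^s$ the sheaf $\NN$ is the truncated Rees module of operators on $P^s$, so its sections of degree $n$ are the operators $L\to L\ot A$ of order $\le n$. Thus, every symbol at $x$ is attained. It remains to multiply by a section of $\om^{-k_0}\ot A^{-1}$ that is nonzero at $x$. Such a section exists for some $k_0>0$, because $\om^{-1}$ is ample on $P^s$.
\end{proof}

\subsection{Initial monomials}\label{initial-sec}

Let $x$ be very stable. By Lemma \ref{span-lem}(i), we can choose three curves $C_{p_i,j_i}$, $i=1,2,3$, with independent tangent vectors at $x$. Choose analytic coordinates $y_1,y_2,y_3$ at $x$ having these curves as axes. The {\it initial monomial} of a nonzero power series is the lexicographically first monomial in its homogeneous part of lowest degree. Let $I(L)\sub\Z_{\ge0}^3$ be the set of exponents of initial monomials of global sections of $L$. It has $h^0(\PP,L)$ elements.

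\begin{prop}\label{initial-prop}
There are constants $k_0$ and $c$ such that for every $L$ and every $b\in I(L)$ the following holds.

\noindent
(i) If $b'\in\Z^3$ and $0\le b'\le b$ coordinatewise, then $b'\in I(L\ot\om^{-k_0})$.

\noindent
(ii) $b_i\le a_{p_i,j_i}(L)+2k_0$.

\noindent
(iii) $b_i\le c\sum_{j\ne j_i}a_{p_i,j}(L)$.
\end{prop}

\begin{proof}
Let $s$ be a section with initial monomial $y^b$. Since $L$ has a nonzero section, it descends to $P^s$. By Lemma \ref{cox-lem}, sections over $P^s$ extend to $\PP$.

(i) Apply to $s$ an operator of order $|b-b'|$ with symbol $\partial^{b-b'}$ at $x$. The lowest homogeneous part of the result is obtained by applying $\partial^{b-b'}$ to that of $s$. So its initial monomial is $y^{b'}$.

(ii) By (i), some section of $L\ot\om^{-k_0}$ has initial monomial $y_i^{b_i}$. Its restriction to $C_{p_i,j_i}$ is nonzero and vanishes to order $b_i$.

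(iii) By Lemma \ref{span-lem}(ii), the pullback of $s$ to the flag variety associated with $(p_i,j_i)$ is nonzero and has multiplicity $|b|$ at a point. This multiplicity is at most the degree of its zero divisor in a fixed projective embedding. The degree is linear in the nonnegative numbers $a_{p_i,j}(L)$, $j\ne j_i$.
\end{proof}

\section{From parabolic bundles to K-stability}

\subsection{Statements}

A stable curve is {\it totally degenerate} if it has $3g-3$ nodes. Its dual graph is then trivalent, with $2g-2$ vertices.

\begin{theorem}\label{main-thm}
Let $g\ge 2$ and $d\in\Z$. There is a Zariski open subset of $\overline{M}_g$, containing all totally degenerate curves without separating nodes, such that $M_C(4,d)$ is K-polystable for every smooth curve $C$ in it. If $d$ is odd, then $M_C(4,d)$ is K-stable and has a K\"ahler--Einstein metric.
\end{theorem}

\begin{cor}\label{hyp-cor}
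These conclusions hold for a general curve, and for a general hyperelliptic curve, of every genus $g\ge 2$.
\end{cor}

\begin{proof}
Take two copies of a totally degenerate stable rational curve with $g+1$ marked points, and glue the corresponding marked points. We get a totally degenerate stable hyperelliptic curve of genus $g$ without separating nodes.
\end{proof}

The proof of Theorem \ref{main-thm} is in Sec.\ \ref{proof-sec}. It uses the following fact, to be proved in Sec.\ \ref{vs-sec}. We call a variety rationally connected if its smooth projective models are.

\begin{prop}\label{vs-prop}
Every $H$-invariant rationally connected closed subvariety of $P$ contains a very stable point.
\end{prop}

\subsection{The degeneration}

Let $C_0$ be a totally degenerate curve without separating nodes, and let $\Ga$ be its dual graph. Since $\Ga$ is trivalent and has no bridges, it has no loops and no cut vertices. Hence any two edges at a vertex lie on a cycle.

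Consider any smoothing of $C_0$ over $\C[[t]]$. After a base change it is the coarse space of a balanced twisted curve $\CC$ with stabilizer $\mu_4$ at each node (see \cite{Ols}). The components of the special fiber $\CC_0$ are copies of $\P^1_{4,4,4}$.

Choose a line bundle of degree $d$ on $\CC_0$ whose fiber at every node is the determinant of the regular representation. This is possible, since the degrees on the components can be any elements of $\frac12+\Z$, and the number of components is even. Extend it to a line bundle $\Lambda$ on $\CC$. Let $\BB$ be the stack of rank $4$ bundles with determinant $\Lambda$ on the fibers of $\CC$, whose fibers at the nodes are regular representations. It is smooth over $\C[[t]]$, as deformations of bundles on a twisted curve are unobstructed.

Restriction to the components gives a map
$$\BB_0\to\prod_{v\in\Ga}\PP_v,\qquad \PP_v\simeq\PP.$$
To recover a bundle from its restrictions, we have to glue the four eigenlines at each node, compatibly with $\Lambda$. So this map is a torsor under the torus $T$, the product of maximal tori of $\operatorname{SL}_4$ indexed by the edges. If $(E_j)$ and $(E'_j)$ are the chains on the two branches of a node, then $E_j/E_{j+1}$ is glued to $E'_{-j}/E'_{1-j}$.

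Decomposing under $T$, we get
\begin{equation}\label{R-eq}
R_k:=H^0(\BB_0,\om_{\BB_0}^{-k})=\bigoplus_{m}R_{k,m},\qquad R_{k,m}=\bigotimes_v H^0(\PP_v,\om^{-k}\ot L_{m,v}).
\end{equation}
Here a character $m$ of $T$ is written as a collection of integers $m_{e,j}$, indexed by the edges $e$ and by $j\in\Z/4$, with $\sum_jm_{e,j}=0$. The line bundles $L_{m,v}$ have label $m_{e,j}$ in position $j$ on the first branch of $e$, and in position $1-j$ on the second. We set
$$R=\bigoplus_{k\ge0} R_k,\qquad X_0=\Proj R.$$

The finite group $G=H^1(\CC,\mu_4)=H^1(\CC_0,\mu_4)$ acts on $\BB$ by tensor product, hence on $R$ and on $X_0$, and it normalizes $T$. Taking characters at the nodes gives a surjection $G\to H_1(\Ga,\Z/4)$. Indeed, a cycle gives an element of $H$ on each component, and these can be glued. An element of $G$ rotates the labels on each edge by the coefficient of this edge in its cycle. The above property of $\Ga$ has two consequences:
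\begin{itemize}
\item the only $G$-invariant character of $T$ is $m=0$;
\item $G$ acts on each factor $\PP_v$ through the whole group $H$.
\end{itemize}

Set $Q=\prod_vP_v=\Proj R^T$ and $Q^s=\prod_vP^s_v$. Let $U$ be the coarse space of the preimage of $\prod_v\PP^s_v$ in $\BB_0$. It is a torsor over $Q^s$ under the quotient of $T$ by a finite subgroup.

\begin{lemma}\label{X0-lem}
The variety $X_0$ is klt Fano, with anticanonical ring $R$. It contains $U$ as an open subset with complement of codimension $\ge2$, and $U$ is the preimage of $Q^s$ under the GIT quotient map $q:X_0^{ss}\to Q$.
\end{lemma}

\begin{proof}
By \eqref{R-eq}, $R$ is the ring of invariants of a diagonalizable group acting on $\bigotimes_v\Cox(P_v)$. By Lemma \ref{cox-lem} and \cite{BGLM}, it is finitely generated and $X_0$ is of klt type. By Lemma \ref{cox-lem} we also have $R_k=H^0(U,\om_U^{-k})$.

The variety $Q^s$ is covered by affine open subsets $Q_s\sub Q$, with $s\in R^T$. The preimage $U_s$ of $Q_s$ is affine, with ring of functions $R_{(s)}$. This gives the open embedding and the last claim. A divisor in $X_0\setminus U$ would make $H^0(U,\om_U^{-k})$ larger than $R_k$ for some $k$. So there is none, and $-K_{X_0}$ is an ample $\Q$-Cartier divisor. Being $\Q$-Gorenstein and of klt type, $X_0$ is klt.
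\end{proof}

\begin{lemma}\label{family-lem}
There is a flat projective $\Q$-Gorenstein family $\XX$ over $\C[[t]]$, with a fiberwise action of $G$, whose special fiber is $X_0$ and whose generic fiber is the moduli space $M_C(4,d)$ for the generic fiber $C$ of $\CC$.
\end{lemma}

\begin{proof}
Set $\RR_k=H^0(\BB,\om^{-k}_{\BB/\C[[t]]})$. Sections on the generic fiber of $\BB$ form the finite-dimensional space $V_k=H^0(M_C(4,d),\om^{-k})$ (see \cite{BLa}). The order along the irreducible divisor $\BB_0$ is a norm on $V_k$, with unit ball $\RR_k$. So $\RR_k$ is a lattice, and $\RR_k/t\RR_k$ embeds into $R_k$.

We claim that $\dim V_k=\dim R_k$. Take $E_0$ and $E'_{-3}$ as the underlying lattices on the two branches of each node. Then the degrees $d_v$ of the underlying bundles add up to $d$. Also, the labels $2k+m_{e,j}$ define mutually dual weights of level $8k$ on the two branches. Passing from degree $d_v$ to degree $0$ rotates the labels at one point by $d_v$. This is fusion with the $d_v$-th power of the simple current. By the factorization rules \cite{TUY}, the dimension of \eqref{R-eq} is therefore that of the space of conformal blocks of genus $g$ and level $8k$ with the $d$-th power of the simple current inserted. By \cite{BLa}, the latter is $\dim V_k$. (The direction of the rotation is irrelevant, since duality exchanges the degrees $d$ and $-d$.)

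Thus, $\RR=\bigoplus\RR_k$ satisfies $\RR/t\RR=R$. By Nakayama's lemma it is finitely generated, and we set $\XX=\Proj\RR$. The fibers are normal, hence so is $\XX$. The classes $-K_{\XX}$ and $\OO(1)$ agree on the generic fiber, and the special fiber is an irreducible principal divisor. So they are $\Q$-linearly equivalent, and $K_\XX$ is $\Q$-Cartier.
\end{proof}

\subsection{K-polystability of the limit}

Let us recall the criterion that we use. Let $X$ be a klt Fano variety with an action of a reductive group $\mathbf G$. For a divisorial valuation $\nu$, let $A(\nu)$ be its log discrepancy, and set
$$S(\nu)=\lim_k\frac{1}{k\,h^0(-kK_X)}\sum_{s}\nu(s),$$
where $k$ is sufficiently divisible and $s$ runs over a basis of $H^0(-kK_X)$ compatible with the filtration by $\nu$ (see \cite{BJ}). A nontrivial $\mathbf G$-equivariant special test configuration gives a $\mathbf G$-invariant {\it special} valuation $\nu$, and its Futaki invariant is a positive multiple of $A(\nu)-S(\nu)$. If all these invariants are positive, then $X$ is K-polystable (see \cite{Zhu,Zhuang}).

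A special valuation is the unique log canonical place of a log canonical pair $(X,B)$ with $-(K_X+B)$ ample (see \cite[Thm.\ 2.30]{LXZ}). By subadjunction \cite{FG}, its center is of Fano type. Hence the center is rationally connected by \cite{Zhang}.

We take for $\mathbf G$ the subgroup of $\Aut(X_0)$ generated by $T$ and $G$.

\begin{theorem}\label{limit-thm}
Every $\mathbf G$-invariant special valuation $\nu$ on $X_0$ satisfies $S(\nu)<A(\nu)$. Hence $X_0$ is K-polystable.
\end{theorem}

\begin{proof}
{\bf Step 1}. Let $Z\sub X_0$ be the center of $\nu$. We claim that it contains a point $u\in U$ such that all components $x_v$ of $q(u)$ are very stable.

Choose a $T$-eigenvector $s\in R_k$, $k>0$, not vanishing identically on $Z$. Since $Z$ is irreducible and $G$-invariant, the product $\prod_{\eta\in G}\eta^*s$ does not vanish identically on $Z$ either. Its weight is $G$-invariant, hence zero. So $Z$ meets $X_0^{ss}$. The closure of the image of $Z\cap X_0^{ss}$ in $P_v$ is rationally connected and $H$-invariant. By Proposition \ref{vs-prop}, its general point is very stable. By Lemma \ref{X0-lem}, a general $u\in Z$ has the required property.

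\noindent
{\bf Step 2}. At each $x_v$ choose coordinates as in Sec.\ \ref{initial-sec}. Together they give coordinates $y_1,\ldots,y_N$ at $q(u)$, where $N=6g-6$. The axis of $y_i$ is one of the curves $C_{p,j}$. It corresponds to a pair $(e_i,j_i)$ such that the line bundle $\om^{-k}\ot L_{m,v}$ has degree $2k+m_{e_i,j_i}$ on it.

The exponents of initial monomials of $R_{k,m}$ form the set $\prod_vI(\om^{-k}\ot L_{m,v})$. Let $\Sigma$ be the semigroup of all triples $(k,m,b)$ with $b$ in this set. Let $\De$ be its Newton--Okounkov body, the closure of the set of points $(m/k,b/k)$. It is compact by Proposition \ref{initial-prop}(ii). It has full dimension $\dim T+N=\dim X_0$, since $\Sigma$ has $\dim R_k$ elements of degree $k$. These elements, divided by $k$, become equidistributed in $\De$ (see \cite{KK,BJ}). Let $(\bar m,\bar b)$ be the barycenter of $\De$. The sum of the weights of $R_k$ is $G$-invariant, so $\bar m=0$.

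\noindent
{\bf Step 3}. We claim that $\bar b_i<1$ for every $i$. Apply Proposition \ref{initial-prop} to large multiples of elements of $\Sigma$. We find that if $(m,b)\in\De$ and $0\le b'\le b$, then $(m,b')\in\De$. We also find that on $\De$ one has
\begin{equation}\label{two-bounds-eq}
b_i\le 2+m_{e_i,j_i},\qquad b_i\le c\sum_{j\ne j_i}(2+m_{e_i,j}).
\end{equation}
Thus, every chord of $\De$ in the direction of $b_i$ is a segment $[0,l]$ with $l\le 2+m_{e_i,j_i}$. The mean of $b_i$ on the chord is $l/2$, so
$$\bar b_i\le (2+\bar m_{e_i,j_i})/2=1.$$

Suppose that equality holds. Then $l=2+m_{e_i,j_i}$ for almost all chords, and hence for all of them, since $\De$ is the closure of its interior. Define a character $m^0$ by $m^0_{e_i,j_i}=6$, by $m^0_{e_i,j}=-2$ for $j\ne j_i$, and by zero on the other edges. We have $R_{k,km^0}\ne0$ for divisible $k$. Indeed, at each end of $e_i$ one weight is a power of the simple current. The other two have all labels $2k$, so they are self-dual and invariant under rotation. The space of conformal blocks is therefore one-dimensional. At the other vertices the line bundle is $\om^{-k}$.

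So $\De$ has a chord over $m^0$. Its length should be $8$, while the second inequality in \eqref{two-bounds-eq} shows that it is $0$. This contradiction proves the claim.

\noindent
{\bf Step 4}. The filtration of $R_k$ by $\nu$ is $T$-invariant, and any two filtrations of a vector space have a common compatible basis. So we can choose a basis of $R_k$ compatible with $\nu$, which consists of $T$-eigenvectors and has distinct initial monomials in each $R_{k,m}$. Near $u$, the product of its elements is a unit times the pullback of a function $f$ on $Q^s$. The initial monomial of $f$ is $y^{B(k)}$, where $B(k)=\sum_{(k,m,b)\in\Sigma}b$.

For suitable positive weights of the variables, $y^{B(k)}$ is the unique term of lowest weight in $f$. By semicontinuity of log canonical thresholds,
$$\lct_u(q^*f)=\lct_{q(u)}(f)\ge\lct(y^{B(k)})=1/\max_iB_i(k).$$
Since the center of $\nu$ contains $u$, this gives $\nu(q^*f)\le A(\nu)\max_iB_i(k)$. Dividing by $k\dim R_k$ and passing to the limit, we obtain
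$$S(\nu)\le A(\nu)\max_i\bar b_i<A(\nu).\qedhere$$
\end{proof}

\begin{lemma}\label{fields-lem}
There are no nonzero $G$-invariant vector fields on $X_0$.
\end{lemma}

\begin{proof}
First, we show that every vector field on $U$ has $T$-weight zero. The tangent bundle of $U$ is an extension of $q^*T_{Q^s}$ by a trivial bundle. So a nonzero field of weight $m$ gives a nonzero element of one of the spaces
$$\bigotimes_{v}H^0(\PP^s_{v},L_{m,v}),\qquad H^0(\PP^s_v,T_{\PP^s_v}\ot L_{m,v})\ot\bigotimes_{v'\ne v}H^0(\PP^s_{v'},L_{m,v'}).$$
Suppose that $m$ is nonzero on an edge $e$. At both ends $v$ of $e$ the bundle $L_{m,v}$ has a negative label, so it has no sections. The two ends are distinct, so all these spaces vanish.

Thus, $T$ is central in $\Aut^0(X_0)$. Since $X_0$ is K-polystable, this group is reductive by \cite{ABHX}, and so is the centralizer of $G$ in it. If the centralizer had positive dimension, it would contain a subgroup $\G_m$ commuting with $\mathbf G$. This would give two nontrivial $\mathbf G$-equivariant product test configurations with opposite Futaki invariants, contrary to Theorem \ref{limit-thm}.
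\end{proof}

\subsection{The proof of Theorem \ref{main-thm}}\label{proof-sec}

The set of curves for which $M_C(4,d)$ is not K-polystable is constructible (see \cite{BLX}). We have to show that its closure in $\overline{M}_g$ contains no curve $C_0$ as above. For this it is enough to prove that for every smoothing of $C_0$ over $\C[[t]]$, the geometric generic fiber of the family $\XX$ of Lemma \ref{family-lem} is K-polystable.

Consider the quotient $\XX/G$ with its branch boundary. It is a $\Q$-Gorenstein family of log Fano pairs, whose fibers are the quotients of the fibers of $\XX$. (The kernels of the actions on the two fibers agree, because the representations of $G$ on $R_k$ and $V_k$ have the same character.) By \cite{LZ}, a log Fano pair is K-polystable if and only if its crepant quotient by a finite group is. So the special fiber is K-polystable by Theorem \ref{limit-thm}.

Its automorphism group is finite by Lemma \ref{fields-lem}, since a vector field tangent to the branch divisor lifts to a $G$-invariant field on $X_0$. Hence it is K-stable. K-stability is an open condition by \cite{BLi,LXZ}, so the generic fiber of $\XX/G$ is K-stable. Applying \cite{LZ} again, we conclude that the generic fiber of $\XX$ is K-polystable.

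For odd $d$ the variety $M_C(4,d)$ is smooth and has no nonzero vector fields by \cite{NR}. So it is K-stable, and it has a K\"ahler--Einstein metric by \cite{CDS,Tian}. \qed

\section{Very stable bundles on invariant subvarieties}\label{vs-sec}

\subsection{Fixed points}

Set $\eta=(1,0,-1)\in H$. The corresponding cyclic cover $\rho$ of $\P^1_{4,4,4}$ is given by $w=z^4$. Its orbifold points are the four roots of $z^4=1$. In this section $i=\sqrt{-1}$, and $\si$ denotes the operator $(\si f)(z)=f(iz)$.

\begin{lemma}\label{fixed-lem}
Every fixed point of $\eta$ in $P$ is stable. Up to a shift of the indices, it is given by the bundle $\bigoplus_{n=0}^3\OO\cdot z^n$, with generic fiber $\C(z)$, and the following chains. At $0$ and $\infty$ they are defined by the order of vanishing on the $z$-line. At $1$ one has
$$E_{1,j}=\{f\in E_{1,0} \ |\ f(x_1)=\ldots=f(x_j)=0\},\qquad 0\le j\le4,$$
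for some ordering $x_1,\ldots,x_4$ of the fourth roots of unity.
\end{lemma}

\begin{proof}
Represent the point by a polystable bundle $E$, and choose an isomorphism $\phi:E\to E\ot\eta$. Multiplying $\phi$ by a suitable polynomial in $\phi^4$, we can assume that $\phi^4=1$. Then $E=\rho_*N$ for a line bundle $N$ on the cover. The fiber of $E$ at $1$ is the regular representation, so the characters of $N$ at the four orbifold points are distinct. They determine the ordering, and we get the stated description.

For $n\not\equiv0$ modulo $4$, the line bundle $N^{-1}\ot(\si^n)^*N$ has degree $0$ and is nontrivial. Hence $\End(E)=\bigoplus_n\Hom(N,(\si^n)^*N)=\C$, and $E$ is stable.
\end{proof}

Let us describe the Higgs fields at such a point. Write
$$\Phi=\Big(\sum_{n\in\Z/4}f_n(z)\si^n\Big)\cdot\frac{dw}{w(w-1)}.$$
The four summands are the components of $\Phi$ in the eigenspaces of $\eta$, so each of them is a Higgs field. The conditions away from $w=1$ say that $f_n$ is a polynomial of degree $\le3$ divisible by $z$. The condition at $w=1$ says that
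\begin{equation}\label{zeros-eq}
f_n(x)=0\quad\text{for every root of unity $x$ such that $i^nx$ does not precede $x$.}
\end{equation}
Thus, $f_0=0$, and \eqref{zeros-eq} prescribes two zeros of $f_2$. It prescribes $l$ zeros of $f_1$ and $4-l$ zeros of $f_3$, where $1\le l\le3$. For $j=1,2,3$ we have
\begin{equation}\label{e-eq}
e_{1,j}(\Phi)=f_n(x_{j+1}),\quad\text{where } i^nx_{j+1}=x_j.
\end{equation}

\begin{lemma}\label{one-index-lem}
For every fixed point of $\eta$ there is an index $j$ such that no nonzero nilpotent Higgs field satisfies $e_{1,j}(\Phi)=0$.
\end{lemma}

\begin{proof}
{\bf Step 1}. Choice of $j$. Replacing $i$ by $-i$ exchanges $f_1$ and $f_3$, so it is enough to consider two cases.

\noindent
{\bf Case 1}. $l=1$. Then $f_3=0$, and $ix_{j+1}=x_j$ for $j=1,2,3$. Take $j=1$. By \eqref{e-eq}, the condition $e_{1,1}(\Phi)=0$ gives $f_1$ one additional zero, at $x_2$.

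\noindent
{\bf Case 2}. $l=2$. The three ratios $x_j/x_{j+1}$ cannot all be $-1$. So we can assume that $x_j=i^3x_{j+1}$ for some $j$. Then the condition $e_{1,j}(\Phi)=0$ gives $f_3$ a third nonzero root, so $f_3=0$.

In both cases the Higgs fields with $e_{1,j}(\Phi)=0$ correspond to the operators
$$\Psi=\alpha\cdot f\si+\beta\cdot h\si^2,\qquad \alpha,\beta\in\C,$$
where $f$ and $h$ are fixed cubic polynomials, each vanishing at $0$ and at two roots of unity.

\noindent
{\bf Step 2}. An operator $F\si^n$, with $F\in\C(z)$, has trace zero over $\C(w)$ unless $4$ divides $n$. Hence
$$\tr\Psi^3=3\alpha^2\beta\cdot\tr F,\qquad F(z)=f(z)f(iz)h(-z).$$
We claim that $\tr F\ne0$. Call a pair of roots of unity $(x,x')$ increasing if $x$ precedes $x'$. By \eqref{zeros-eq}, each increasing pair among
\begin{equation}\label{triangle-eq}
(x,ix),\quad (ix,-x),\quad (-x,x)
\end{equation}
contributes a factor $z-x$ to $F$. There are always one or two such pairs. Since $\deg F=9$, we get
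$$F=c\,z^3(z^4-1)(z-y)(z-y'),\qquad \tr F=-4c\,(y+y')\,w(w-1),$$
with $c\ne0$. So we have to check that $y'\ne-y$.

In Case 1 the prescribed zeros give exactly the factor $z^4-1$. The additional zero of $f$ gives $\{y,y'\}=\{x_2,-ix_2\}$, as required. In Case 2, $y$ and $y'$ are the two values of $x$ for which two of the pairs \eqref{triangle-eq} are increasing. The lists \eqref{triangle-eq} for $x$ and for $-x$ together contain all four pairs $(x',ix')$, as well as $(-x,x)$ and $(x,-x)$. So they contain $l+1=3$ increasing pairs, whereas $y'=-y$ would require four. This proves the claim.

\noindent
{\bf Step 3}. If $\Psi$ is nilpotent, then $\alpha^2\beta=0$ by Step 2. The operators $f\si$ and $h\si^2$ are invertible on $\C(z)$, so $\alpha=\beta=0$.
\end{proof}

\subsection{The proof of Proposition \ref{vs-prop}}

Let $Z\sub P$ be $H$-invariant and rationally connected. An equivariant resolution of $Z$ has no higher cohomology of the structure sheaf. By the holomorphic Lefschetz formula, $\eta$ has a fixed point on it. Let $x\in Z$ be the image of this point. By Lemma \ref{fixed-lem}, $x$ lies in the irreducible variety $Z^s=Z\cap P^s$.

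For $j\in\Z/4$, let $W_j\sub P^s$ be the set of points having a nonzero nilpotent Higgs field with $e_{1,j}(\Phi)=0$. It is closed, being the image of a closed subset of $\P(T^*P^s)$. The group $H$ permutes the four sets $W_j$ transitively. The map $E_{1,0}/E_{1,1}\to E_{1,4}/E_{1,5}$ induced by $\Phi^4$ is the product of the four maps $e_{1,j}(\Phi)$. So one of these vanishes whenever $\Phi$ is nilpotent.

Suppose that $Z$ has no very stable points. Then $Z^s$ is contained in the union of the $W_j$, hence in one of them. Since $Z^s$ is $H$-invariant, it is contained in all of them. In particular, $x\in W_j$ for every $j$, which contradicts Lemma \ref{one-index-lem}. \qed

\end{document}
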